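\documentclass[12pt]{article}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Cov}{\mathsf{C}}
\newcommand{\Pres}{\mathsf{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gt}{\tilde g}
\newcommand{\mt}{\tilde m}
\newcommand{\Gt}{\tilde\Gamma}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}

\title{Scaling limit of 4-dimensional $|\varphi|^4$ spins\\ in the ordered phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

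\begin{abstract}
We consider the weakly coupled $n$-component $|\varphi|^4$ model on $\Z^4$, for
every $n\ge1$, as the critical point is approached from the ordered side. The
infinite volume limit may be taken first. We prove that the fluctuations of the
spin field about its magnetisation converge to one massive and $n-1$ massless
Gaussian free fields. The mass is $\sqrt2$ times the mass at the same distance
from the critical point on the disordered side. The proof keeps a positive mass
in the covariance, and uses it in place of the quartic term to control large
fields and the largest scales.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

The 4-dimensional $|\varphi|^4$ model is well understood at its critical point
and on the disordered side of it. For $n=1$ and weak coupling, Gaussian behaviour
and logarithmic corrections were established in \cite{GK85,FMRS87,HT87}.
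Aizenman and Duminil-Copin \cite{ADC21} proved, for $n=1$ and any coupling, that
scaling limits from this side are Gaussian. For all $n\ge1$ and weak coupling,
Bauerschmidt, Brydges and Slade \cite{BBS14} found the asymptotics of the
susceptibility and Gaussian scaling limits on the torus. Park \cite{Park25} has
determined torus scaling limits at the critical point.

On the ordered side, the prediction is that the fluctuations converge to a free
massive (Higgs) field and $n-1$ free massless (Goldstone) fields
\cite{LW88,LW89}. This is the form of triviality which underlies the bound on the
Higgs mass of \cite{DN83}. The ordered phase is described in
\cite[Section~1.1]{BBS14} as beyond the methods used there. The analysis of
Ba{\l}aban and O'Carroll \cite{BO99} applies at low temperature, away from the
critical point, and that of Lohmann \cite{Lohm18} concerns the magnetisation on
the critical isotherm for $n=1$. We know of no earlier scaling limit from the
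ordered side in dimension 4, for any $n$. In this paper we prove the prediction
for all $n\ge1$ at weak coupling.

We use a covariance estimate of Bauerschmidt, Slade, Tomberg and Wallace
\cite{BSTW}, introduced to study the correlation length of order $p$ in the
disordered phase. Beyond the mass scale, the terms of the finite-range
decomposition of $(-\Delta+m^2)^{-1}$ decay as if the field had arbitrarily large
dimension. Large fields are then suppressed by the covariance, and the quartic
term is no longer needed for this purpose. Here the estimate serves to sum
the largest scales, and the mass in the covariance plays a similar role for large
constant fields, although the physical squared mass is negative.

\subsection{Definition of the model}

\subsubsection{The $|\varphi|^4$ model}

Let $L$ be a large even integer and let $\Lambda=\Lambda_N=\Z^4/L^N\Z^4$. We write
$\Delta$ for the nearest-neighbour Laplacian and $(\cdot,\cdot)$ for the $\ell^2$
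inner product. For $g>0$ and $\nu\in\R$, let $\langle\cdot\rangle_N$ denote
expectation for the probability measure on $(\R^n)^\Lambda$ proportional to
\begin{equation}\label{e:model}
 \exp\Big(-\tfrac12(\varphi,-\Delta\varphi)
 -\sum_{x\in\Lambda}\big(\tfrac14g|\varphi_x|^4+\tfrac12\nu|\varphi_x|^2\big)\Big)
 \,d\varphi .
\end{equation}
The \emph{pressure} $\Pres_N$ is $|\Lambda|^{-1}$ times the logarithm of the total
mass of \eqref{e:model}. We write $a\sim b$ if $a/b\to1$ as $\eps\downarrow0$. We
write $a\lesssim b$ if $a=O(b)$ uniformly in small $\eps$ and in $N$, and
$a\asymp b$ if $a\lesssim b\lesssim a$.

\subsubsection{Critical point and rescaled field}

Let $\chi(\nu)=\lim_N\sum_x\langle\varphi_0^1\varphi_x^1\rangle_N$. By
\cite{BBS14}, for small $g$ there are $\nu_c<0$ and $A>0$ such that
$\chi(\nu_c+\eps)\sim A\eps^{-1}(\log\eps^{-1})^{(n+2)/(n+8)}$. The proof there
associates to each small $\eps>0$ a mass $m=m(\eps)$ and a field strength
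$z_0=z_0(\eps)=O(g)$, convergent as $\eps\downarrow0$, such that
\begin{equation}\label{e:mdef}
 m^2=\frac{1+z_0}{\chi(\nu_c+\eps)} .
\end{equation}
By \cite{BSTW}, the correlation lengths of finite order at $\nu_c+\eps$ are
asymptotic to those of a free field of mass $m$.

From now on the model is taken at $\nu=\nu_c-\eps$, while $m$ and $z_0$ keep their
values from $\nu_c+\eps$. We set
\begin{equation}
 \lambda=\frac{16\pi^2}{(n+8)\log\eps^{-1}},\qquad \phi=(1+z_0)^{-1/2}\varphi .
\end{equation}
For $f\in C_c^\infty(\R^4)$, the \emph{rescaled field} and its spatial average are
the $\R^n$-valued random variables
\begin{equation}
 \Psi(f)=\frac1m\int_{\R^4}f(y)\,\phi_{\lfloor y/m\rfloor}\,dy,\qquad
 \bar\Psi=\frac1{m|\Lambda|}\sum_{x\in\Lambda}\phi_x .
\end{equation}

\subsection{Main result}

Let $\mathsf e,\mathsf H,\mathsf G$ be independent, with $\mathsf e$ uniform on the
unit sphere of $\R^n$, $\mathsf H$ the scalar centred Gaussian field on $\R^4$ with
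covariance $(-\Delta+2)^{-1}$, and $\mathsf G$ the $n$-component centred Gaussian
field with covariance $(-\Delta)^{-1}$. Define
\begin{equation}
 \Psi_\infty(f)=\mathsf H(f)\,\mathsf e+\mathsf G(f)-(\mathsf G(f)\cdot\mathsf e)\,\mathsf e .
\end{equation}

\begin{theorem}\label{thm:mr}
Let $n\ge1$, let $L$ be even and sufficiently large, and let $g>0$ be sufficiently
small. Let $\nu=\nu_c-\eps$, and let $N=N(\eps)$ be any integers with
$mL^N\ge\log\eps^{-1}$. For all $f_1,\dots,f_r\in C_c^\infty(\R^4)$, as
$\eps\downarrow0$,
\begin{equation}\label{e:mr}
 \Big(\lambda^{1/2}\bar\Psi,\ \big(\Psi(f_i)-\bar\Psi{\textstyle\int}f_i\big)_{i\le r}\Big)
 \ \Longrightarrow\ \Big(\mathsf e,\ \big(\Psi_\infty(f_i)\big)_{i\le r}\Big)
\end{equation}
in distribution. All joint moments of the last $r$ entries also converge.
\end{theorem}

Since $N(\eps)$ has no upper bound, the convergence is uniform in the volume. In
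particular, one may first let $N\to\infty$ along any subsequence.

For $n=1$, the limit is a massive free field which is independent of the sign of
the magnetisation. For general $n$, the mass in lattice units is asymptotic to
$\sqrt2\,m$, so the universal ratio of the masses on the two sides of the
transition is $\sqrt2$. Also, the squared mass divided by the square of the
background field $m\bar\Psi$ is asymptotic to $2\lambda$, which is the relation
used in \cite{DN83}. The theorem identifies the mass of the limiting field. We do
not prove exponential decay of truncated correlations at fixed $\eps$.

The proof has three parts. We run the renormalisation group with the positive mass
$m$ in the covariance, and stop it $O(\log\lambda^{-1})$ scales before the mass
scale (Section~\ref{sec:rg}). We integrate the remaining scales directly, on a
torus whose side is a small power of $\lambda^{-1}$ times $m^{-1}$
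(Sections~\ref{sec:beyond}--\ref{sec:pf}). Reflection positivity then transfers
the result to all larger tori (Section~\ref{sec:mrpf}).

\section{Proof of main result}\label{sec:mrpf}

We first state Proposition~\ref{prop:torus}, which concerns only two tori, and
deduce Theorem~\ref{thm:mr} from it. Three exponents are fixed throughout:
\begin{equation}
 \kappa=10^{-2},\qquad \eta=10^{-4},\qquad \omega=10^{-5}.
\end{equation}
Let $N_0$ be the least integer such that $R=mL^{N_0}\ge\lambda^{-\omega}$. Thus
$R\asymp\lambda^{-\omega}$.

For $f\in C_c^\infty(\R^4)$ we have $\Psi(f)=\sum_x\mathsf f_x\phi_x$, where
$\mathsf f_x=m^{-1}\int_{m(x+[0,1)^4)}f$ obeys
\begin{equation}\label{e:test}
 \sum_x\mathsf f_x=m^{-1}{\textstyle\int}f,\qquad \|\mathsf f\|_1\lesssim m^{-1},\qquad
 \|\mathsf f\|_2\lesssim m,\qquad \|\Delta\mathsf f\|_2\lesssim m^3 .
\end{equation}
Let $\mathsf d(p)\asymp|p|^2$ be the Fourier multiplier of $-\Delta$ on
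$[-\pi,\pi]^4$. Suppose that $mL^N\to\infty$, that
$0\le\hat\Sigma(p)\lesssim1/\mathsf d(p)$, and that
$m^2\hat\Sigma(mq)\to\Sigma_\infty(q)$ locally uniformly in $q\ne0$. Since
$|m\hat{\mathsf f}(mq)|\lesssim(1+|q|)^{-2}$, dominated convergence gives
\begin{equation}\label{e:Riemann}
 \frac1{|\Lambda|}\sum_{p\ne0}|\hat{\mathsf f}(p)|^2\hat\Sigma(p)\to
 \int_{\R^4}|\hat f(q)|^2\Sigma_\infty(q)\frac{dq}{(2\pi)^4}.
\end{equation}
We also use Gaussian domination \cite{FSS76}, which holds for all $\nu$ because
$L$ is even. As $1+z_0\ge\frac12$, it implies that
\begin{equation}\label{e:IR}
 \langle e^{(h,\phi)}\rangle_N\le e^{(h,(-\Delta)^{-1}h)}
 \qquad\text{if }h:\Lambda\to\R^n\text{ and }\textstyle\sum_xh_x=0 .
\end{equation}

Fix test functions $\rho,f_1,\dots,f_r$ with $\int\rho=1$ and $\int f_i=0$. Fix a
bounded Lipschitz function $\mathsf F$ on $(\R^n)^{r+1}$ which is invariant under
the diagonal action of $O(n)$, and set
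\[
 F=\mathsf F\big(\lambda^{1/2}\Psi(\rho),\Psi(f_1),\dots,\Psi(f_r)\big),\qquad
 F_\infty=\Ex\,\mathsf F\big(\mathsf e,\Psi_\infty(f_1),\dots,\Psi_\infty(f_r)\big).
\]
After a translation, $F$ depends only on the spins in a cube $Q_0$ whose side
$b\asymp m^{-1}$ is a power of $L$. Repeated reflection in the hyperplanes between
sites which bound $Q_0$ tiles the torus by cubes $Q$. It carries $F$ to a function
$F_Q$ of the spins in $Q$.

\begin{prop}\label{prop:torus}
Under the hypotheses of Theorem~\ref{thm:mr} on $n,L,g,\nu$:
\begin{enumerate}
\item[(i)] $\Pres_{N_0}-\Pres_{N_0+1}=o(m^4)$ as $\eps\downarrow0$.
\item[(ii)] There is a constant $C_F$ such that, for $|t|\le1$,
\[
 \limsup_{\eps\downarrow0}\frac{b^4}{|\Lambda_{N_0}|}
 \log\Big\langle e^{t\sum_QF_Q}\Big\rangle_{N_0}\le tF_\infty+C_Ft^2 .
\]
\end{enumerate}
\end{prop}

Sections~\ref{sec:rg}--\ref{sec:pf} are devoted to the proof of
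Proposition~\ref{prop:torus}.

\begin{proof}[Proof of Theorem~\ref{thm:mr}]
Let $\Pres_N^t$ be the pressure with the factor $e^{t\sum_QF_Q}$ inserted in
\eqref{e:model}. By symmetry, $\langle F_Q\rangle_N=\langle F\rangle_N$. Jensen's
inequality and Lemma~\ref{lem:RP} below give, for $N\ge N_0$,
\[
 t\langle F\rangle_N\le b^4(\Pres_N^t-\Pres_N)
 \le b^4(\Pres_{N_0}^t-\Pres_{N_0})+16\,b^4(\Pres_{N_0}-\Pres_{N_0+1}).
\]
By Proposition~\ref{prop:torus},
$\limsup t\langle F\rangle_N\le tF_\infty+C_Ft^2$. We divide by $|t|$ and let
$t\to0$ from both sides, to get $\langle F\rangle_N\to F_\infty$. Both laws are
$O(n)$-invariant, so averaging over $O(n)$ removes the invariance assumption on
$\mathsf F$. Hence $(\lambda^{1/2}\Psi(\rho),(\Psi(f_i)))$ converges in
distribution to $(\mathsf e,(\Psi_\infty(f_i)))$ whenever $\int f_i=0$ for all $i$.

Let $\rho_D=D^{-4}\rho(\cdot/D)$. For general $f$,
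\[
 \Psi(f)-\bar\Psi{\textstyle\int}f=\Psi\big(f-\rho_D{\textstyle\int}f\big)
 +\big(\Psi(\rho_D)-\bar\Psi\big){\textstyle\int}f .
\]
By \eqref{e:Riemann}--\eqref{e:IR},
$\limsup\langle|\Psi(\rho_D)-\bar\Psi|^2\rangle_N=O(D^{-2})$, and
$\Ex|\Psi_\infty(\rho_D)|^2$ obeys the same bound. The case $D=1$ shows that
$\lambda^{1/2}(\Psi(\rho)-\bar\Psi)\to0$ in probability. Letting $D\to\infty$ gives
\eqref{e:mr}. By \eqref{e:Riemann}--\eqref{e:IR}, the variables
$\Psi(f)-\bar\Psi\int f$ have uniformly Gaussian tails, so their moments converge.
\end{proof}

The lemma used above rests on positivity of the transfer operator. The
monotonicity and convexity in its proof are classical; see \cite{GRS72,FILS78}.

\begin{lemma}\label{lem:RP}
For $N\ge N_0$, we have $\Pres_N^t\le\Pres_{N_0}^t$ and
$\Pres_{N_0}-\Pres_N\le16(\Pres_{N_0}-\Pres_{N_0+1})$.
\end{lemma}

\begin{proof}
Consider tori whose sides $l_1,\dots,l_4$ are multiples of $2b$, and fix
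$l_2,l_3,l_4$. The bonds between adjacent layers normal to the first axis give the
kernel $e^{-\frac12|\varphi-\varphi'|^2}$, which defines a positive operator
$\mathcal K$. Let $\mathcal D$ be the Hilbert--Schmidt operator given by all
factors within one slab of cubes, and let
$\mathcal S=\mathcal K^{1/2}\mathcal D\mathcal K^{1/2}$. The next slab is the mirror
image of this one, so the partition function is
$\tr(\mathcal S\mathcal S^*)^{l_1/2b}$. Consequently the pressure is nonincreasing
in $l_1$, and $l_1$ times the pressure is convex in $l_1$. The same holds in each
direction. This proves the first inequality.

Now let $t=0$, $l=L^{N_0}$, $N>N_0$, and $E=\Pres_{N_0}-\Pres_{N_0+1}$. By
monotonicity, the sixteen tori with sides in $\{l,Ll\}$ have pressures in
$[\Pres_{N_0}-E,\Pres_{N_0}]$. As a function of one side, convexity gives
$\Pres(l')\ge\Pres(Ll)-(\Pres(l)-\Pres(Ll))$ for $l'\ge Ll$. Thus the eight tori with
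$l_1=L^N$ and other sides in $\{l,Ll\}$ have pressures in
$[\Pres_{N_0}-2E,\Pres_{N_0}]$. We repeat this in the other three directions.
\end{proof}

\section{Renormalisation group method}\label{sec:rg}

This section states the results that we take from
\cite{BS1,BBS3,BS4,BS5,BBS14,BBS15}. It then extends the flow to $\nu<\nu_c$. A
summary of the method can be found in \cite[Sections~3--4]{BSTW}.

\subsection{Progressive integration}

Let $\Cov=(-\Delta+m^2)^{-1}$ and set
\begin{equation}\label{e:initial}
 g_0=g(1+z_0)^2,\qquad \nu_0^c=(1+z_0)(\nu_c+\eps)-m^2,\qquad
 \nu_0=\nu_0^c-2(1+z_0)\eps .
\end{equation}
At scale $i$, a triple $V=(g,\mu,z)$ with norm $\max\{|g|,|\mu|,|z|\}$ stands for
\[
 V(X)=\sum_{x\in X}\big(\tfrac14g|\phi_x|^4+\tfrac12\nu|\phi_x|^2
 +\tfrac12z\,\phi_x\cdot(-\Delta\phi)_x\big),\qquad \nu=L^{-2i}\mu .
\]
Let $V_0=(g_0,\nu_0,z_0)$ and $Z_0=e^{-V_0(\Lambda)}$. The law of $\phi$ is
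proportional to $Z_0$ times the Gaussian measure with covariance $\Cov$.

We use the decomposition $\Cov=\Cov_1+\dots+\Cov_{N-1}+\Cov_{N,N}$ of \cite{BBS3}.
Its terms are positive semi-definite and invariant under lattice symmetries. For
$i<N$, the term $\Cov_i$ does not depend on $N$, and $\Cov_{i;0,x}=0$ for
$|x|\ge\frac12L^i$. Let $j_m=\lfloor\log_Lm^{-1}\rfloor$ be the mass scale. The
estimate on which \cite{BSTW} is built (Lemma~4.1 and Proposition~4.2 there) is
that, for any fixed $s\ge0$ and multi-index $\alpha$,
\begin{equation}\label{e:decay}
 |\nabla^\alpha\Cov_{i;0,x}|\le c_{L,s,\alpha}\,L^{-(2+|\alpha|)i-2s(i-j_m)_+}.
\end{equation}
It applies also to $\Cov_{N,N}$ when $N\ge N_0$. We use it with $s=1$. Let $Z_i$ be
the convolution of $Z_0$ with the Gaussian measure with covariance
$\Cov_1+\dots+\Cov_i$.

\subsection{Coordinates and norms}

An $i$-\emph{polymer} $X$ is a union of $|X|$ blocks of side $L^i$ from the standard
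paving of $\Lambda$. Blocks which touch, even at a corner, are connected. The
neighbourhood $X^\Box$ consists of the blocks within 15 steps of $X$. The method
represents $Z_i$ as
\begin{equation}\label{e:rep}
 Z_i=e^{-u_i|\Lambda|}\sum_X\prod_{B\not\subset X}I_i(B)\prod_{X'\in{\rm Comp}(X)}K_i(X'),
 \qquad I_i(B)=e^{-V_i(B)}(1+W_i(B)).
\end{equation}
Here $K_i(X)$ depends on the field in $X^\Box$. Also, $W_i(B)$ is an
$O(n)$-invariant polynomial of degree at most 6 in the field in $B^\Box$. It is
determined by $V_i$, covariant under translations, and independent of $N$.
Initially $u_0=0$, $W_0=0$, and $K_0$ vanishes on nonempty polymers.

For $\mathfrak h>0$ and a fixed integer $p_\Phi\ge4$, let
$\|\phi\|_{\Phi(\mathfrak h)}=\mathfrak h^{-1}\max_{x,|\alpha|\le p_\Phi}
L^{i|\alpha|}|\nabla^\alpha\phi_x|$. The seminorm $\|\phi\|_{\Phi(X,\mathfrak h)}$ is the
infimum of $\|\phi-f\|_{\Phi(\mathfrak h)}$ over $f$ which vanish on $X$. For
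$\|\phi\|_{\tilde\Phi(X,\mathfrak h)}$ the infimum is over $f$ which are affine on $X$.
Of the $T_\phi$ seminorm of \cite{BS1} we need only that, for $r\le9$ and $H$
depending on the field in $X$,
\begin{equation}\label{e:Tphi}
 |D^rH(\phi)(f_1,\dots,f_r)|\lesssim\|H\|_{T_\phi(\mathfrak h)}\prod_l\|f_l\|_{\Phi(X,\mathfrak h)} .
\end{equation}
There is a nonincreasing sequence $\gt_i$ with $\gt_0\asymp g_0$ and
$\gt_{i+1}\ge\frac12\gt_i$, and a sequence $\vartheta_i\le1$ which is bounded below
for $i\le j_m$. The two field scales are $\ell_i=\ell_0L^{-i}$ and
$h_i\asymp\gt_i^{-1/4}L^{-i}$. The constant $\ell_0$ may be taken as large as
desired, depending on $L$ (see \cite[Lemma~4.1]{BSTW}). With $\|K\|$ the
$\mathcal W_i$ norm of \cite{BS5}, and with large constants $C_{\mathcal D}$ and $M$,
the domain at scale $i$ is
\[
 \mathbb D_i=\{(V,K):\ g>C_{\mathcal D}^{-1}\gt_i,\ \|V\|<C_{\mathcal D}\gt_i,\
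 \|K\|<4M\vartheta_i\gt_i^3\}.
\]

\subsection{Known results}

\begin{theorem}[\cite{BS4,BS5,BBS14}]\label{thm:rg}
Let $L$, and then $\ell_0$ and $C_{\mathcal D}$, be sufficiently large, and let $g$
and $\eps$ be sufficiently small.
\begin{enumerate}
\item[(a)] For $i<\min\{j_m,N-1\}$ there is a smooth map
$(V,K)\mapsto(u_+-u,V_+,K_+)$ on $\mathbb D_i$ which carries \eqref{e:rep} from scale
$i$ to scale $i+1$. It has the form
\[
 V_+=(g,\,L^2\mu+\mathsf c_ig,\,z)+\mathcal Q_i(V)+\mathcal R_i(V,K),\qquad
 \mathsf c_i=(n+2)L^{2(i+1)}\Cov_{i+1;0,0},
\]
where $\mathcal Q_i$ is quadratic with bounded coefficients. Moreover,
$\|K_+\|\le M\vartheta_{i+1}\gt_{i+1}^3$, $\|D_KK_+\|\le1$, and
\[
 \|D_V^pD_K^q\mathcal R_i\|+\|D_V^pD_K^qK_+\|=O(\gt_i^{\,3-p-3q})\qquad(p+q\le2).
\]
The constants are uniform in $g$. For a given $V_0$, the resulting $u_i$ and $V_i$
do not depend on $N$.
\item[(b)] If $(V_i,K_i)\in\mathbb D_i$ and $i<N$, then
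$\|W_i(B)\|_{T_0(\ell_i)}\lesssim\gt_i^2$. Also, for some $\mathfrak a>0$ and all
connected $X$,
\begin{align*}
 \|K_i(X)\|_{T_0(\ell_i)}&\lesssim\gt_i^{\,3+\mathfrak a(|X|-16)_+},\\
 \|K_i(X)\|_{T_\phi(h_i)}&\lesssim\gt_i^{\,3/4+\mathfrak a(|X|-16)_+}
 \prod_{B\subset X}\exp\big(\tfrac12\|\phi\|^2_{\tilde\Phi(B^\Box,\ell_i)}\big).
\end{align*}
\item[(c)] The flow started from $(g_0,\nu_0^c,z_0)$ stays in the domains. Its
coupling constants $V_i^c$ are defined for all $i\ge0$, and obey
$\|V_i^c\|\le\frac12C_{\mathcal D}\gt_i$, $g_i^c\ge2C_{\mathcal D}^{-1}\gt_i$, and
$V^c_{i+1}=(g^c_i,L^2\mu^c_i+\mathsf c_ig^c_i,z^c_i)+O(\gt_i^2)$.
\item[(d)] Uniformly in $i\ge j_m-(\log\eps^{-1})^{1/2}$,
\[
 g_i^c\sim\lambda,\qquad
 \frac{\partial\nu_i}{\partial\nu_0}\Big|_{\nu_0=\nu_0^c}\sim\frac{m^2}{(1+z_0)\eps}.
\]
\end{enumerate}
\end{theorem}

Part (a) is a weakened form of the main theorems of \cite{BS5}, as formulated for
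this model in \cite[Section~3]{BBS14}. Part (b) combines the bound on $W$ in
\cite{BS4} with the definition of the $\mathcal W_i$ norm. Part (c) is the
construction of the critical flow in \cite[Section~3]{BBS14} and \cite{BBS15}. The
factors 2 are available for large $C_{\mathcal D}$ because this flow is within
$O(\gt_i^2|\log\gt_i|)$ of an explicit quadratic flow. Part (d) collects the
following facts from the proof of \cite[Theorem~1.1]{BBS14}. First,
$g_\infty^c\sim\lambda$, and the increments of $g_i^c$ are $O(\vartheta_i\gt_i^2)$,
with $\vartheta_i$ decaying geometrically beyond $j_m$. Second,
$\partial\nu_i/\partial\nu_0=(g^c_i/g_0)^{(n+2)/(n+8)}(c+O(\gt_i))$ with $c=1+O(g)$.
Third, the limit of this derivative as $i\to\infty$ is $-\chi'/\chi^2$ at
$\nu_c+\eps$, and $-\chi'\sim\chi/\eps$.

\subsection{The flow below the critical point}

\begin{prop}\label{prop:stop}
There is a scale $j=j(\eps)$ with $m^2L^{2j}\asymp\lambda$ such that, for
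$N\ge N_0$, the flow started from \eqref{e:initial} reaches $\mathbb D_j$. Its
coupling constants $g_*,\nu_*,z_*$ at scale $j$ satisfy
\begin{equation}\label{e:adef}
 g_*\sim\lambda,\qquad |z_*|+L^{2j}|\nu_*|\lesssim\lambda,\qquad
 a:=\nu_*+(n+2)g_*\sum_{i>j}\Cov_{i;0,0}\sim-2m^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $j$ be the largest integer with $m^2L^{2j}\le c_1\lambda$, for a small constant
$c_1$. Then $j_m-j=O(\log\lambda^{-1})$, so Theorem~\ref{thm:rg}(d) applies at scale
$j$. Let $x_i(\delta)=(V_i,K_i)$ be the flow started from $\nu_0^c+\delta$, for
$\delta$ between $\delta_*=-2(1+z_0)\eps$ and $0$. Dots denote derivatives in
$\delta$.

We claim that, for large constants $B_1,B_2$ and small $g$, as long as the flow
remains in the domains,
\begin{equation}\label{e:cone}
 \dot\mu_i\ge\tfrac34L^2\dot\mu_{i-1}>0,\quad |\dot g_i|,|\dot z_i|\le B_1\gt_i\dot\mu_i,\quad
 \|\dot K_i\|\le B_1\gt_i^2\dot\mu_i,\quad |\ddot\mu_i|\le B_2\dot\mu_i^2 .
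\end{equation}
At $i=0$ we have $\dot\mu_0=1$ and the other derivatives vanish. Suppose that the
second and third bounds hold at scale $i$, and that $B_1\gt_i\le1$. By
Theorem~\ref{thm:rg}(a), $\dot\mu_{i+1}=L^2\dot\mu_i(1+O(B_1\gt_i))$, and
\[
 |\dot g_{i+1}|,|\dot z_{i+1}|\le(B_1+O(1))\gt_i\dot\mu_i,\qquad
 \|\dot K_{i+1}\|\le(B_1+O(1))\gt_i^2\dot\mu_i .
\]
Since $L$ is large, this advances the first three bounds.

For the fourth, we use the norm $|x|=|\mu|+b_1(|g|+|z|)+b_2\|K\|$. If $b_1$ and then
$b_2$ are large, and $g$ is small, the derivative of the map in (a) has norm at most
$2L^2$. Its second derivative, applied to $(\dot x_i,\dot x_i)$, is
$O(\dot\mu_i^2)$ by the bounds on $\dot x_i$. Hence
$|\ddot x_{i+1}|\le2L^2|\ddot x_i|+O(\dot\mu_i^2)$. As
$\dot\mu_{i+1}^2\ge\frac12L^4\dot\mu_i^2$, induction gives
$|\ddot x_i|\le B_2\dot\mu_i^2$, and \eqref{e:cone} is proved.

The last bound in \eqref{e:cone} states that $1/\dot\mu_i$ is $B_2$-Lipschitz in
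$\delta$. For $i\le j$ we have
$|\delta_*|\dot\mu_i(0)\le|\delta_*|\dot\mu_j(0)\sim2m^2L^{2j}\le2c_1\lambda$.
Therefore $\dot\mu_i(\delta)=\dot\mu_i(0)(1+O(\lambda))$ and
$\|V_i(\delta)-V_i^c\|\le3c_1\lambda$. Since $\lambda\lesssim\gt_i$, for small $c_1$
parts (a) and (c) show, by induction on $i\le j$, that $x_i(\delta)\in\mathbb D_i$ for
all $\delta$ in the interval. Integration of the derivatives now gives
\[
 \nu_*-\nu_j^c\sim-2m^2,\qquad g_*-g_j^c=O(\lambda^2).
\]

Finally, for $i\ge j$, part (c) gives
$\nu^c_{i+1}-\nu^c_i=(n+2)g_i^c\Cov_{i+1;0,0}+O(\lambda^2L^{-2i})$ and
$g_i^c-g_j^c=O((i-j)\lambda^2)$. Also $\nu_i^c\to0$. Summing over $i\ge j$, we find
$\nu_j^c+(n+2)g_j^c\sum_{i>j}\Cov_{i;0,0}=O(\lambda^2L^{-2j})=o(m^2)$. This proves
\eqref{e:adef}.
\end{proof}

\subsection{Pointwise bounds at the stopping scale}

Blocks and polymers are now at scale $j$, and we drop this subscript from
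$V,W,I,K$. Let $B^*$ be the cube of sites within distance $20L^j$ of the block $B$.
We define
\[
 |\phi|_B=\max_{x\in B^*}\max_{|\alpha|\le p_\Phi}L^{j(1+|\alpha|)}|\nabla^\alpha\phi_x|,
\]
and we define $[\phi]_B$ in the same way with the restriction $|\alpha|\ge2$. With
$\bar p=p_\Phi+4$, the lattice Sobolev inequality \cite{BS1} gives
\begin{equation}\label{e:Sob}
 |\phi|_B^2\le cL^{-2j}\sum_{x\in B^*}\sum_{|\alpha|\le\bar p}L^{2j|\alpha|}|\nabla^\alpha\phi_x|^2 .
\end{equation}
The same bound holds for $[\phi]_B^2$, with the sum restricted to $|\alpha|\ge2$.

\begin{lemma}\label{lem:point}
Let $A_B=-V(B)+W(B)+\frac12V(B)^2$ and $A_B'=I(B)-1-A_B$. There is a constant
$\cc=O(\ell_0^{-2})$ such that, for all $\phi$, all connected $X$, and
$r\in\{2,9\}$,
\begin{gather}
 |K(X)|\lesssim\lambda^{(3+r)/4+\frac12\mathfrak a(|X|-16)_+}
 \big(1+\max_{B\subset X}|\phi|_B\big)^r\prod_{B\subset X}e^{\cc[\phi]_B^2},\label{e:Kpt}\\
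 |I(B)|\le1+O(\lambda)e^{\cc[\phi]_B^2},\label{e:Ipt}\\
 |A_B|\lesssim\lambda(1+|\phi|_B)^8,\qquad
 |A_B'|\lesssim\lambda^3(1+|\phi|_B)^{12}e^{\cc[\phi]_B^2}.\label{e:Apt}
\end{gather}
\end{lemma}

\begin{proof}
Multiplication by a smooth cutoff shows that
$\|\phi\|_{\Phi(X^\Box,\ell_j)}\le c\ell_0^{-1}\max_{B\subset X}|\phi|_B$. If we first
subtract the affine Taylor polynomial of $\phi$, it shows that
$\|\phi\|_{\tilde\Phi(B^\Box,\ell_j)}\le c\ell_0^{-1}[\phi]_B$. Now expand
$t\mapsto K(X,t\phi)$ to order $r-1$. We bound the coefficients with the $T_0(\ell_j)$
estimate in Theorem~\ref{thm:rg}(b), and the remainder with the $T_\phi(h_j)$
estimate. Since $\ell_j/h_j\asymp\lambda^{1/4}$, this gives \eqref{e:Kpt}.

Let $E=\sum_{x\in B}|\phi_x|^4$. By H\"older's inequality and \eqref{e:adef},
\[
 V(B)\ge\tfrac14g_*E-O(\lambda)(E^{1/2}+E^{1/4}[\phi]_B)
 \ge\tfrac18\lambda E-O(\lambda)(1+[\phi]_B^2).
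\]
Norms on affine functions are equivalent, so $|\phi|_B\lesssim E^{1/4}+[\phi]_B$.
Thus $|W(B)|\lesssim\lambda^2(1+|\phi|_B)^6\lesssim\lambda^2(1+E^{3/2}+[\phi]_B^6)$. For
small $\lambda$ we have $e^{-\lambda E/8}(1+O(\lambda^2)E^{3/2})\le1$, and
\eqref{e:Ipt} follows. For \eqref{e:Apt}, we use
$|V(B)|\lesssim\lambda(1+|\phi|_B)^4$ and
$|A_B'|\le(|V(B)|^3+|V(B)W(B)|)\max\{1,e^{-V(B)}\}$.
\end{proof}

\section{Beyond the stopping scale}\label{sec:beyond}

For the rest of the paper, $N\in\{N_0,N_0+1\}$. Let
$k=\lfloor\kappa\log_L\lambda^{-1}\rfloor$ and $J=j+k$. Let $\Ncal$ be the number of
$j$-blocks. Then
\begin{equation}\label{e:scales}
 L^k\asymp\lambda^{-\kappa},\qquad m^2L^{2J}\asymp\lambda^{1-2\kappa},\qquad
 m^4|\Lambda|\asymp R^4,\qquad \Ncal\asymp\lambda^{-2}R^4 .
\end{equation}
We call an event \emph{negligible} if its probability is $O(e^{-\lambda^{-\eta}})$.

\subsection{Covariance bounds}

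We define
\begin{gather*}
 w=\sum_{i\le J}\Cov_i,\qquad \Gamma=\Cov-w,\qquad \Gamma'=\sum_{J<i<N_0}\Cov_i,\\
 \sigma=\sum_{i>J}\Cov_{i;0,0},\qquad \mt^{-2}=\hat\Gamma(0),\qquad
 S=m^2(1-L^{2J}\Delta)^{\bar p}.
\end{gather*}
The numbers $\sigma$ and $\mt$ do not depend on $N$. By \eqref{e:decay},
$\|w\|\lesssim L^{2J}$ in operator norm and $\sigma\lesssim L^{-2J}$. Hence
\begin{equation}\label{e:mt}
 \mt^2=m^2(1+O(\lambda^{1-2\kappa})),\qquad
 m^2\hat\Gamma(mq)\to(1+|q|^2)^{-1}\ \text{ locally uniformly}.
\end{equation}
We also use the norm
$\|\theta\|_*=\max_{x,|\alpha|\le p_\Phi}L^{J(1+|\alpha|)}|\nabla^\alpha\theta_x|$, for
which $|\theta|_B\le L^{-k}\|\theta\|_*$.

\begin{lemma}\label{lem:cov}
(i) We have $\|\Gamma_{0,\cdot}\|_2\lesssim\log\lambda^{-1}$ and
$\|S\Gamma\|_\HS\lesssim R^3$.

(ii) The operator $\Gamma-\Gamma'$ is positive semi-definite, and
\[
 \|(\Gamma-\Gamma')_{0,\cdot}\|_2\lesssim R^{-2},\qquad \tr S(\Gamma-\Gamma')\lesssim1,\qquad
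 |\Gamma_{0,0}-\Gamma'_{0,0}|+|\sigma-\Gamma'_{0,0}|\lesssim m^2R^{-4}.
\]

(iii) Let $\theta$ be a random field with
$\log\Ex e^{(h,\theta)}\lesssim R^2(h,\Gamma h)$ for all $h$. Then
$\Prob(\|\theta\|_*>t)\lesssim\lambda^{-3}e^{-ct^2/R^2}$. In particular, the event
$\|\theta\|_*>\lambda^{-\eta}$ is negligible, and $\Ex\|\theta\|_*^r\lesssim R^{2r}$ for
each fixed $r$.
\end{lemma}

\begin{proof}
For $i>J$, the finite range and \eqref{e:decay} bound the $\ell^2$ norm of
$(1-L^{2J}\Delta)^{\bar p}\Cov_{i;0,\cdot}$ by $O(L^{-2(i-j_m)_+})$. Thus each of the
$O(\log\lambda^{-1})$ scales below $j_m$ contributes $O(1)$, and the scales above
$j_m$ are summable. For a translation-invariant kernel, the Hilbert--Schmidt norm is
$|\Lambda|^{1/2}$ times the $\ell^2$ norm of a row. This gives (i). The operator
$\Gamma-\Gamma'$ involves only scales $i\ge N_0$, at which $L^{-2(i-j_m)}\lesssim R^{-2}$,
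and (ii) follows.

For (iii), by \eqref{e:decay} each component of
$L^{J(1+|\alpha|)}\nabla^\alpha\theta_x$ is sub-Gaussian with variance parameter
$O(R^2)$. By \eqref{e:Sob} at scale $J$, the square of the maximum over a $J$-block
is at most a constant times an average of squares of such variables. Jensen's
inequality gives the tail bound for one block, and there are at most
$\lambda^{-3}$ blocks.
\end{proof}

\subsection{Integration up to scale $J$}

Let $\zeta$ be Gaussian with covariance $\sum_{j<i\le J}\Cov_i$, so that
$Z_J(\psi)=\Ex Z_j(\psi+\zeta)$. For a $j$-polymer $X$, let
\[
 G(X)=\prod_{B\subset X}\exp\big(2\cc[\zeta]_B^2+\cc L^{-2k}|\zeta|_B^2\big).
\]

\begin{lemma}\label{lem:reg}
If $\ell_0$ is large enough, depending on $L$, then $\Ex G(X)\le2^{|X|}$. Also
$\Ex|\zeta|_B^r\lesssim1$ for each fixed $r$.
\end{lemma}

\begin{proof}
By \eqref{e:Sob}, $\log G(X)$ is bounded by a nonnegative quadratic form in $\zeta$.
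We write it as $(\zeta',T\zeta')$ with $\zeta'$ standard Gaussian. By
\eqref{e:decay}, $\tr T\le c_L\cc|X|$. The operator norm of
$L^{2j(|\alpha|-1)}\nabla^\alpha\Cov_i\nabla^{\alpha*}$ is at most
$c_LL^{2(1-|\alpha|)(i-j)}$. Its sum over $j<i\le J$ is at most $c_L$ if
$|\alpha|\ge2$, and at most $c_LL^{2k}$ otherwise. Thus $\|T\|\le c_L\cc$. When
$\|T\|\le\frac14$ we have $\Ex e^{(\zeta',T\zeta')}\le e^{2\tr T}$, so the first claim
holds for small $\cc$. The second follows from \eqref{e:Sob} and \eqref{e:decay}.
\end{proof}

\begin{prop}\label{prop:step}
Let $\psi=y+\theta$, with $y$ constant and $|\theta|_B\le1$ for all $B$. Let
$\mathsf y=L^j|y|$.
\begin{enumerate}
\item[(i)] For all $y$,
$\log Z_J(\psi)\le-u_j|\Lambda|+O(\Ncal)(\lambda+\lambda^{5/4-2\kappa}\mathsf y^2)$.
\item[(ii)] If $\mathsf y\le\lambda^{-\kappa}$, then
$\log Z_J(\psi)=-u|\Lambda|-V'(\psi)+Y(\psi)+O(\lambda^{1/2})$, where
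\[
 V'(\psi)=\sum_x\Big(\tfrac14g_*|\psi_x|^4+\tfrac12\big(a-(n+2)g_*\sigma\big)|\psi_x|^2\Big)
 +\tfrac12z_*(\psi,-\Delta\psi).
\]
\end{enumerate}
The constant $u=u_j+O(\lambda L^{-4j})$ does not depend on $N$. The polynomial $Y$ is
$O(n)$-invariant. It is the sum over $j$-blocks of the translates of one polynomial,
which does not depend on $N$ and has range $O(L^J)$. For $r=0,1,2$ and all fields
$\psi,f$,
\begin{equation}\label{e:Ybd}
 |D^rY(\psi)(f,\dots,f)|\lesssim\lambda^{2-4\kappa}
 \big(1+\max_B|\psi|_B\big)^{16-r}\sum_B|f|_B^r .
\end{equation}
\end{prop}

\begin{proof}
We have $[\psi]_B\le1$ and $|\psi|_B\le1+\mathsf y$. Also, for fixed $r$,
$(1+|\zeta|_B)^r\lesssim L^{rk}e^{\cc L^{-2k}|\zeta|_B^2}$. We use repeatedly that at
most $C^r$ connected polymers of $r$ blocks contain a given block.

(i) At $\phi=\psi+\zeta$, \eqref{e:Ipt} and \eqref{e:Kpt} with $r=2$ give
\[
 |I(B)|\le1+O(\lambda)G(B),\qquad
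 |K(X)|\le C^{|X|}\lambda^{5/4-2\kappa+\frac12\mathfrak a(|X|-16)_+}(1+\mathsf y)^2G(X).
\]
We insert these bounds in \eqref{e:rep}, expand the product over blocks, and apply
Lemma~\ref{lem:reg} to each term. Dropping the constraints between polymers, we
obtain (i).

(ii) In \eqref{e:rep}, replace $I(B)$ by $1+tA_B+t^3A_B'$ and each $K(X')$ by
$t^3K(X')$. Omit the factor $e^{-u_j|\Lambda|}$, and let $\mathcal Z(t)$ be the
expectation over $\zeta$. Then $\mathcal Z(0)=1$ and
$\mathcal Z(1)=e^{u_j|\Lambda|}Z_J(\psi)$. Expansion of the product expresses
$\mathcal Z(t)$ as a sum over families of disjoint connected sets $\gamma$. Each
$\gamma$ carries one of the factors $tA_B$, $t^3A_B'$, $t^3K(X')$, and sets of the
last kind do not touch each other. By \eqref{e:Apt} and \eqref{e:Kpt} with $r=9$,
the factor is at most $a_\gamma G(\gamma)$ in absolute value, where $a_\gamma$ is
respectively
\[
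 C|t|\lambda^{1-8\kappa},\qquad C|t|^3\lambda^{3-12\kappa},\qquad
 C^{|X'|}|t|^3\lambda^{3-9\kappa+\frac12\mathfrak a(|X'|-16)_+}.
\]
Let $t$ be complex with $|t|\le T=\lambda^{-1+13\kappa}$. A $J$-block contains
$L^{4k}$ blocks of scale $j$. Hence, for any fixed $D$ and small $\eps$, the sum of
$a_\gamma(2D)^{|\gamma|}$ over all $\gamma$ which meet a given $J$-block is at most 1.

We group the families according to the union $U$ of the $J$-blocks that they meet.
The covariance of $\zeta$ has range $\frac12L^J$, so the expectation factors over the
components of $U$. Thus $\mathcal Z(t)$ is the partition function of a gas of
connected $J$-polymers which do not touch. If $U$ consists of $|U|_J$ blocks, then
$|U|_J\le\sum|\gamma|$ for each family that contributes to it. By
Lemma~\ref{lem:reg}, its activity is therefore at most
\[
 D^{-|U|_J}\exp\Big(\sum_{\gamma\subset U}a_\gamma(2D)^{|\gamma|}\Big)\le(e/D)^{|U|_J}
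\]
in absolute value. For large $D$, the criterion of Koteck\'y and Preiss \cite{KP86}
shows that $\log\mathcal Z(t)$ is analytic and bounded by $\Ncal$ in $|t|<T$. By
Cauchy's estimate, $\log\mathcal Z(1)$ equals the sum of the first two Taylor
coefficients,
\[
 \sum_B\Ex A_B+\frac12\sum_{B\ne B'}{\rm Cov}(A_B,A_{B'})-\frac12\sum_B(\Ex A_B)^2,
\]
up to an error $O(\Ncal T^{-3})=O(\lambda^{1-39\kappa}R^4)=O(\lambda^{1/2})$.

We define $Y$ to be this expression plus $\Ex V(\Lambda,\psi+\zeta)$. By
\eqref{e:adef}, the latter equals $V'(\psi)$ plus $|\Lambda|$ times a constant of
order $\lambda L^{-4j}$, which we put into $u$. Each term of $Y$ has degree at most
16 and is at least of second order in $\lambda$. For given $B$, the covariance
vanishes for all but $O(L^{4k})$ blocks $B'$. Thus \eqref{e:Ybd} follows from
\eqref{e:Tphi}, Theorem~\ref{thm:rg}(b), and the moment bound in
Lemma~\ref{lem:reg}.
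\end{proof}

\subsection{Suppression of large fields}

Write $\phi$ as the sum of independent Gaussian fields with covariances $w$ and
$\Gamma$, call the second one $\psi$, and weight their joint law by $Z_0(\phi)$. Then
$\phi$ has the law of the model, and the law of $\psi$ is proportional to $Z_J$ times
the Gaussian measure with covariance $\Gamma$. The weight depends only on $\phi$, so
\begin{equation}\label{e:cond}
 \psi=\Gamma\Cov^{-1}\phi+\psi',
\end{equation}
where $\psi'$ is independent of $\phi$ and Gaussian. Its covariance is
$w\Gamma\Cov^{-1}$, which is bounded by both $w$ and $\Gamma$.

Let $\psi=y+\theta$, where $y$ is the spatial average of $\psi$. We define $v>0$ and
$m_H$ by
\begin{equation}\label{e:vdef}
 g_*v^2=-(\mt^2+a),\qquad m_H^2=2g_*v^2 .
\end{equation}
They do not depend on $N$. By \eqref{e:adef} and \eqref{e:mt},
$v\sim m\lambda^{-1/2}\asymp L^{-j}$ and $m_H^2\sim2m^2$.

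The bounds on $K$ in Theorem~\ref{thm:rg} provide no decay for large constant
fields. In the next proof, as in \cite{BSTW}, the mass in the covariance provides it.

\begin{prop}\label{prop:loc}
Outside a negligible event, $y\ne0$ and $\|\psi-vy/|y|\|_*\le\lambda^{-2\eta}$.
\end{prop}

\begin{proof}
On nonzero modes, $\Cov^{-1}(-\Delta)^{-1}\lesssim R^2$. Also
$\Gamma\Cov^{-1}\le1$. By \eqref{e:IR} and \eqref{e:cond}, $\theta$ therefore
satisfies the hypothesis of Lemma~\ref{lem:cov}(iii). We may thus condition on a
field $\theta$ with $\|\theta\|_*\le\lambda^{-\eta}$, for which
$|\theta|_B\lesssim\lambda^{\kappa-\eta}$. The conditional density of $y$ is
proportional to $e^{-H(y)}$, where
\[
 H(y)=\tfrac12\mt^2|\Lambda||y|^2-\log Z_J(y+\theta)-u|\Lambda|+\tfrac14g_*v^4|\Lambda| .
\]
Let $\mathsf y=L^j|y|$ and $\mathsf v=L^jv\asymp1$. The first term of $H$ is of order
$\Ncal\lambda\mathsf y^2$. By Proposition~\ref{prop:step}(i), it follows that
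$H(y)\ge c\,\Ncal\lambda\mathsf y^2$ for $\mathsf y>\lambda^{-\kappa}$.

For $\mathsf y\le\lambda^{-\kappa}$ we use Proposition~\ref{prop:step}(ii). The term of
$V'(y+\theta)$ which is linear in $\theta$ vanishes, since $\sum_x\theta_x=0$. Also
$L^{2j}\sigma\lesssim\lambda^{2\kappa}$ and $|Y|\lesssim\Ncal\lambda^{2-20\kappa}$. Hence
\[
 H(y)=\tfrac14g_*\Ncal(\mathsf y^2-\mathsf v^2)^2
 +O\big(\Ncal\lambda^{1+2\kappa-2\eta}(1+\mathsf y^2)\big).
\]
Now $(\mathsf y^2-\mathsf v^2)^2\ge c(\mathsf y-\mathsf v)^2(1+\mathsf y^2)$. We compare with
the shell $|\mathsf y-\mathsf v|\le\lambda$, and conclude that for a large constant $C$
the event $|\mathsf y-\mathsf v|>C\lambda^{\kappa-\eta}$ has conditional probability at
most $\lambda^{-C}\exp(-\Ncal\lambda^{1+2\kappa-2\eta})$. This is negligible. On the
complement, $\|y-vy/|y|\|_*=L^k|\mathsf y-\mathsf v|\lesssim\lambda^{-\eta}$, and the
claim follows.
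\end{proof}

\section{Proof of Proposition~\ref{prop:torus}}\label{sec:pf}

\subsection{Gaussian approximation}

By $O(n)$ invariance we may rotate $y$ to the direction of the first basis vector
$e_1$. We then write $\psi=ve_1+\xi$, where the components $\xi^2,\dots,\xi^n$ have
spatial average zero. Let $\Acal$ be the convex set of such $\xi$ with
$\|\xi\|_*\le\lambda^{-2\eta}$. All fields are restricted to the range of $\Gamma$.
The operator $\Gamma^{-1}-\mt^2$ annihilates constants, so by \eqref{e:vdef}
\begin{equation}\label{e:action}
 \tfrac12(\psi,\Gamma^{-1}\psi)+V'(\psi)-Y(\psi)
 =-\tfrac14g_*v^4|\Lambda|+\tfrac12(\xi,(\Gamma^{-1}-\mt^2)\xi)
 +\tfrac12m_H^2\|\xi^1\|_2^2+P(\xi),
\end{equation}
where
\[
 P(\xi)=g_*\sum_x\Big(v\xi_x^1|\xi_x|^2+\tfrac14|\xi_x|^4
 -\tfrac{n+2}2\sigma|ve_1+\xi_x|^2\Big)+\tfrac12z_*(\xi,-\Delta\xi)-Y(ve_1+\xi).
\]
The quadratic part of \eqref{e:action} defines a centred Gaussian measure with
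expectation $\tilde\Ex$. Its covariance $\Gt$ is diagonal in the components, with
multipliers
\[
 \Gt^\parallel(p)=\frac{\hat\Gamma(p)}{1+(m_H^2-\mt^2)\hat\Gamma(p)},\qquad
 \Gt^\perp(p)=\frac{\hat\Gamma(p)}{1-\mt^2\hat\Gamma(p)}\ \ (p\ne0),\qquad \Gt^\perp(0)=0,
\]
for the first component and the others respectively. We have
$\hat\Gamma\le(\mathsf d+m^2)^{-1}$, and $\mathsf d(p)\gtrsim m^2R^{-2}$ for $p\ne0$. With
\eqref{e:mt}, this gives
\begin{equation}\label{e:pos}
 1-\mt^2\hat\Gamma(p)\ge\frac{\mathsf d(p)}{2(\mathsf d(p)+m^2)}\qquad(p\ne0).
\end{equation}
Consequently, as Fourier multipliers,
\begin{equation}\label{e:Gt}
 \Gt\le2/\mathsf d,\qquad \Gt\lesssim R^2\Gamma,\qquad |\Gt-\Gamma|\lesssim R^2m^2\Gamma^2 .
\end{equation}
In particular, Lemma~\ref{lem:cov}(iii) applies to $\tilde\Ex$, and
$\|S\Gt\|_\HS\lesssim R^5$.

\begin{lemma}\label{lem:P}
For all fields $\xi$ and $f$,
\begin{equation}\label{e:Hess}
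 |D^2P(\xi)(f,f)|\lesssim\lambda^\kappa(1+\|\xi\|_*)^{14}(f,Sf).
\end{equation}
Moreover, $\tilde\Ex\|\Gt^{1/2}\nabla P\|_2^2\lesssim\lambda^\kappa$.
\end{lemma}

\begin{proof}
We have $|\xi_x|\le L^{-J}\|\xi\|_*$, $g_*vL^{-J}\asymp m^2\lambda^\kappa$, and
$\lambda L^{-2J}\asymp m^2\lambda^{2\kappa}$. These bound the terms of $P$ other than
$Y$, using $-\Delta\le L^{-2J}m^{-2}S$ for the term with $z_*$. By \eqref{e:Sob},
\begin{equation}\label{e:SobS}
 \sum_B|f|_B^2\lesssim\lambda^{-1}(f,Sf).
\end{equation}
With \eqref{e:Ybd}, this bounds the Hessian of $Y$ by a multiple of
$\lambda^{1-4\kappa}(1+\|\xi\|_*)^{14}S$, and proves \eqref{e:Hess}.

A symmetric operator between $-S$ and $S$ has the form $S^{1/2}TS^{1/2}$ with
$\|T\|\le1$. By H\"older's inequality for Schatten norms, \eqref{e:Hess} thus implies
\begin{equation}\label{e:HessHS}
 \|\Gt^{1/2}D^2P(\xi)\Gt^{1/2}\|_\HS\lesssim\lambda^\kappa(1+\|\xi\|_*)^{14}R^5 .
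\end{equation}
By the Gaussian Poincar\'e inequality, the total variance of $\Gt^{1/2}\nabla P$ is
$O(\lambda^{2\kappa}R^{66})=O(\lambda^\kappa)$.

It remains to bound its mean. The terms other than $Y$ contribute to
$\tilde\Ex\nabla P$ the constant field
\[
 g_*v\big(3\Gt^\parallel_{0,0}+(n-1)\Gt^\perp_{0,0}-(n+2)\sigma\big)e_1 .
\]
By \eqref{e:Gt} and Lemma~\ref{lem:cov}, both $\Gt^\parallel_{0,0}$ and
$\Gt^\perp_{0,0}$ equal $\sigma+O(R^3m^2)$. After application of $\Gt^{1/2}$, the
squared norm of this field is therefore
$O((g_*vR^3m^2)^2|\Lambda|m_H^{-2})=O(\lambda R^{10})$. Finally, \eqref{e:Ybd},
\eqref{e:SobS} and the Cauchy--Schwarz inequality give
\[
 \|\Gt^{1/2}\nabla Y\|_2\lesssim\lambda^{2-4\kappa}(1+\|\xi\|_*)^{15}
 \big(\Ncal\lambda^{-1}\|S\Gt\|\big)^{1/2}.
\]
The expectation of the right-hand side is $O(\lambda^{1/2-4\kappa}R^{35})$. Both
contributions are small enough.
\end{proof}

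\begin{lemma}\label{lem:L2}
For $t=1,2$, we have $\tilde\Ex\big[e^{-t(P-\tilde\Ex P)};\Acal\big]\to1$ as
$\eps\downarrow0$.
\end{lemma}

\begin{proof}
Let $\pi_0$ be the Gaussian measure conditioned on $\Acal$, and let $\pi_t$ be the
probability measure proportional to $e^{-tP}\pi_0$. We use coordinates in which
$\Gt$ is the identity. On $\Acal$, the right-hand side of \eqref{e:HessHS} is
$O(\lambda^{\kappa-28\eta}R^5)=o(1)$. Hence $\pi_t$ lives on a convex set and its
potential has Hessian at least $\frac12$. It therefore satisfies the logarithmic
Sobolev inequality of Bakry and \'Emery (see \cite{BL00} for convex sets). We apply
this to the relative entropy of $\pi_0$ with respect to $\pi_t$, and obtain
\[
 0\le\log\pi_0(e^{-tP})+t\pi_0(P)\le t^2\pi_0\big(\|\Gt^{1/2}\nabla P\|_2^2\big)
 \lesssim\lambda^\kappa .
\]
The complement of $\Acal$ is negligible under $\tilde\Ex$, and
$|P|\lesssim\lambda^{-3}(1+\|\xi\|_*)^{16}$. Thus $\pi_0(P)=\tilde\Ex P+o(1)$, and the
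lemma follows.
\end{proof}

Proposition~\ref{prop:step}(ii) applies on $\Acal$. In polar coordinates for $y$, the
Jacobian $|y|^{n-1}$ equals $v^{n-1}(1+o(1))$ uniformly on $\Acal$. By
Proposition~\ref{prop:loc}, \eqref{e:action} and Lemma~\ref{lem:L2}, the law of $\xi$
on $\Acal$ therefore has density $(1+o(1))e^{-(P-\tilde\Ex P)}$ with respect to the
Gaussian measure. By Lemma~\ref{lem:L2} with $t=2$, for small $\eps$ and any
$H\ge0$,
\begin{equation}\label{e:CS}
 \Ex[H(\xi);\Acal]\le2\big(\tilde\Ex H^2\big)^{1/2}.
\end{equation}

\subsection{The observables}

\begin{proof}[Proof of Proposition~\ref{prop:torus}(ii)]
Let $\mathsf f^Q$ be the reflection into $Q$ of the lattice version of one of the test
functions. We first show that, outside a negligible event,
\begin{equation}\label{e:replace}
 |(\mathsf f^Q,\phi-\psi)|\le\lambda^{1/4}\qquad\text{for all }Q .
\end{equation}
By \eqref{e:cond}, $\phi-\psi=w\Cov^{-1}\phi-\psi'$. By \eqref{e:test}, the variance of
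$(\mathsf f^Q,\psi')$ is $O(m^2\|w\|)=O(\lambda^{1-2\kappa})$. By \eqref{e:IR}, the
contribution of the nonzero modes of $\phi$ is sub-Gaussian with variance parameter
$O(\|w\|^2m^4R^2)=O(\lambda)$. The spatial average $\bar\phi$ contributes
$O(\|w\|m|\bar\phi|)$. By \eqref{e:cond} and Proposition~\ref{prop:loc},
$|\bar\phi|\lesssim v$ outside a negligible event, so this contribution is
$O(\lambda^{1/2-2\kappa})$. The number $n_Q$ of cubes is of order $R^4$, and
\eqref{e:replace} follows.

On $\Acal$ we have $|\xi_x|\le L^{-J}\lambda^{-2\eta}=o(v)$. Hence, uniformly in $Q$,
the first argument of $F_Q$, evaluated at $\psi$, is $e_1+o(1)$. Since $\int f_i=0$,
the others are $(\mathsf f_i^Q,\xi)$. Therefore, outside a negligible event,
\[
 \sum_QF_Q=\Sigma(\xi)+o(n_Q),\qquad
 \Sigma(\xi)=\sum_Q\mathsf F\big(e_1,(\mathsf f_1^Q,\xi),\dots,(\mathsf f_r^Q,\xi)\big).
\]
The negligible event contributes at most $e^{O(R^4)-\lambda^{-\eta}}$ to the
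exponential moment. This is smaller than $e^{-Cn_Q}$ for any fixed $C$, because
$\eta>4\omega$. Since $|\Sigma|\lesssim n_Q$, \eqref{e:CS} gives
\begin{equation}\label{e:toG}
 \log\big\langle e^{t\sum_QF_Q}\big\rangle_{N_0}\le\tfrac12\log\tilde\Ex e^{2t\Sigma}+o(n_Q).
\end{equation}

By \eqref{e:test} and the Poincar\'e inequality in $Q$,
$|(\mathsf f_i^Q,h)|\lesssim\|\nabla h\|_{\ell^2(Q)}$. Hence
$|\Sigma(\xi+h)-\Sigma(\xi)|\lesssim n_Q^{1/2}\|\nabla h\|_2$. Since
$\Gt\le2/\mathsf d$, Gaussian concentration gives
\[
 \tfrac12\log\tilde\Ex e^{2t\Sigma}\le t\,\tilde\Ex\Sigma+C_Ft^2n_Q .
\]
By reflection invariance, all terms of $\Sigma$ have the same expectation. By
\eqref{e:mt} and $m_H^2\sim2m^2$,
\[
 m^2\Gt^\parallel(mq)\to\frac1{|q|^2+2},\qquad m^2\Gt^\perp(mq)\to\frac1{|q|^2}.
\]
Thus \eqref{e:Riemann} and the invariance of $\mathsf F$ show that
$\tilde\Ex\Sigma/n_Q\to F_\infty$. With \eqref{e:toG}, this completes the proof.
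\end{proof}

\subsection{The pressure}

\begin{proof}[Proof of Proposition~\ref{prop:torus}(i)]
The total mass of \eqref{e:model} equals
$(2\pi(1+z_0))^{n|\Lambda|/2}(\det\Cov)^{n/2}$ times the Gaussian expectation of
$Z_J(\psi)$. By Proposition~\ref{prop:loc}, restriction to $\Acal$ changes it by a
factor $1+o(1)$. The integral over the direction of $y$ gives a factor of order
$(v^2\mt^2|\Lambda|)^{(n-1)/2}=e^{O(\log\lambda^{-1})}$. By \eqref{e:action} and
Lemma~\ref{lem:L2},
\begin{equation}\label{e:pres}
 |\Lambda|\Pres_N=c_\eps|\Lambda|+\tfrac n2\log\det\Cov-\tfrac12D_+-\tfrac{n-1}2D_-
 -\tilde\Ex P+O(\log\lambda^{-1}),
\end{equation}
where $c_\eps$ does not depend on $N$, and
\begin{equation}\label{e:Dpm}
 D_+=\sum_p\log\big(1+(m_H^2-\mt^2)\hat\Gamma(p)\big),\qquad
 D_-=\sum_{p\ne0}\log\big(1-\mt^2\hat\Gamma(p)\big).
\end{equation}
The error term is $o(R^4)=o(m^4|\Lambda|)$. The three determinant terms are handled
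by Lemma~\ref{lem:det}, so only $\tilde\Ex P$ remains.

Let $\Ex'$ be the Gaussian expectation with covariance $\Gamma'$ in every component.
We interpolate linearly between $\Gamma'$ and $\Gt$. Lemma~\ref{lem:cov}(iii) applies
along the interpolation. Gaussian integration by parts, followed by \eqref{e:Hess},
\eqref{e:Gt} and Lemma~\ref{lem:cov}, gives
\[
 |\tilde\Ex P-\Ex'P|\lesssim\lambda^\kappa R^{28}\tr\big(S|\Gt-\Gamma'|\big)
 \lesssim\lambda^\kappa R^{28}\big(R^2\|S\Gamma\|_\HS^2+1\big)
 \lesssim\lambda^\kappa R^{36}=o(1).
\]
The polynomial $P$ is a sum of translates of a polynomial of range $O(L^J)$, and
$\Gamma'$ has range $\frac12L^{N_0-1}$. Neither depends on $N$. Hence
$|\Lambda|^{-1}\Ex'P$ is the same for $N=N_0$ and $N=N_0+1$, and the proof is
complete.
\end{proof}

\appendix
\section{Gaussian determinants}

We prove here the elementary estimate that was applied to \eqref{e:pres}.

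\begin{lemma}\label{lem:det}
Each of $|\Lambda|^{-1}\log\det\Cov$ and $|\Lambda|^{-1}D_\pm$ changes by $o(m^4)$ when
$N=N_0$ is replaced by $N=N_0+1$.
\end{lemma}

\begin{proof}
The heat kernel of $\Z^4$ obeys $p_\tau(x)\le C\tau|x|^{-6}$ for $x\ne0$. The
difference between $|\Lambda|^{-1}\log\det\Cov$ and its infinite volume limit is
therefore
\[
 \int_0^\infty e^{-m^2\tau}\sum_{x\in\Z^4\setminus\{0\}}p_\tau(L^Nx)\,\frac{d\tau}\tau
 \lesssim m^{-2}L^{-6N}\lesssim m^4R^{-6}.
\]

For $D_\pm$, let $h\sim\pm m^2$ be the coefficient of $\hat\Gamma$ in \eqref{e:Dpm}, and
write $\log(1+x)=x-\frac12x^2+\varrho(x)$. Up to $O(|\Lambda|^{-1})=o(m^4)$ from the
zero mode, the first two terms contribute
$h\Gamma_{0,0}-\frac12h^2\|\Gamma_{0,\cdot}\|_2^2$ to $|\Lambda|^{-1}D_\pm$. By
Lemma~\ref{lem:cov}, replacement of $\Gamma$ by $\Gamma'$ changes this by
$O(m^4R^{-2}\log\lambda^{-1})=o(m^4)$. The result is the same on both tori.

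For the third term, let $p=mq$ with $q\ne0$. By \eqref{e:pos},
$|\varrho(h\hat\Gamma(p))|\lesssim(1+|q|)^{-6}\log(2+|q|^{-1})$. Hence \eqref{e:mt} and
dominated convergence give, on either torus,
\[
 \frac1{m^4|\Lambda|}\sum_{p\ne0}\varrho(h\hat\Gamma(p))\to
 \int_{\R^4}\varrho\Big(\frac{\pm1}{1+|q|^2}\Big)\frac{dq}{(2\pi)^4}. \qedhere
\]
\end{proof}

\end{document}
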